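\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,esint,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\X}{\mathfrak X}
\newcommand{\Hn}{\mathbb H_n}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\tchi}{\tilde\chi}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Failure of Uhlenbeck's theorem in Heisenberg groups]{Failure of Uhlenbeck's theorem in the Heisenberg group and consequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $p$-Laplace system in Heisenberg groups. In Euclidean space its solutions have H\"older continuous gradients, by Uhlenbeck's theorem. In Heisenberg groups the same holds for the horizontal gradient of scalar solutions, and Mallick and Sil conjectured that their regularity theorems extend to systems. We show that they do not. For every sufficiently large $p$ we find $n$ and a Lipschitz, one-homogeneous map $u:\Hn\to\R^n$ such that
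$$\operatorname{div}_{\mathbb H}\left(|\X u|^{p-2}\X u\right)=0,\qquad n\le|\X u|^2\le n+1,$$
and $\X u$ is discontinuous. Thus excess decay, Schauder estimates and the nonlinear Stein theorem all fail for systems. Such examples also exist for the nondegenerate $p$-Laplace system.
\end{abstract}
\maketitle

\section{Introduction and main results}
Let $\Hn$ be the $n$-th Heisenberg group and let $\X u$ denote the horizontal gradient. This article concerns maps $u:\Omega\subset\Hn\to\R^N$ which solve
\begin{equation}\label{system}
\operatorname{div}_{\mathbb H}\left((\mu^2+|\X u|^2)^{\frac{p-2}{2}}\X u\right)=0,
\end{equation}
where $1<p<\infty$ and $\mu\ge0$. The case $\mu=0$ is the $p$-Laplace system. Weak solutions are the local minimizers of the convex integral $\int(\mu^2+|\X u|^2)^{p/2}$. The basic question is whether $\X u$ must be continuous.

\textbf{Systems in the Euclidean case :} Minimizers of general convex vectorial integrals can be singular \cite{Necas,SverakYan}. Uhlenbeck \cite{Uhlenbeck} discovered that this does not happen for integrands of $p$-Laplace type which depend only on $|\nabla u|$. The reason is Bochner's formula, which makes the energy density a subsolution of a scalar equation. Her theorem and the associated excess decay estimates \cite{GiaquintaModica,DiBenedettoManfredi} underlie the gradient theory of such systems, including the nonlinear Stein theorem of Kuusi-Mingione \cite{KuusiMingione}. See \cite{Ok} for recent developments.

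\textbf{Setting of Heisenberg groups :} Here Bochner's formula contains a commutator term without a sign. For $N=1$ one can compensate for it, since the vertical derivative $\partial_tu$ solves a scalar linear equation. After the works \cite{Capogna,Domokos,ManfrediMingione,MZZ}, H\"older continuity of $\X u$ was proved by Zhong \cite{Zhong} for $p\ge2$ and by Mukherjee-Zhong \cite{MukherjeeZhong} for $1<p<2$. See \cite{CittiMukherjee} for step two structures and \cite{CCZ} for a survey. Mallick-Sil \cite{MallickSil} then obtained the excess decay estimate
\begin{equation}\label{excess}
\fint_{B_\rho}\left|\X u-(\X u)_\rho\right|\le C\Big(\frac\rho R\Big)^{\alpha}\fint_{B_R}\left|\X u-(\X u)_R\right|,
\end{equation}
and deduced H\"older estimates and a nonlinear Stein theorem. They conjectured, in the introduction of \cite{MallickSil}, that these results remain true for $N>1$. For systems, the closest earlier results are the partial regularity theorems of Capogna-Garofalo \cite{CapognaGarofalo} and F\"oglein \cite{Foglein}, which allow a singular set of measure zero.

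\textbf{A counterexample in Heisenberg groups :} Our main result says that the singular set can be nonempty for the $p$-Laplace system itself.

\begin{theorem}\label{main}
There is an absolute constant $\delta_0>0$ with the following property. Let $0<\delta<\delta_0$, let $n$ be even and sufficiently large in terms of $\delta$, and let
$$n^{1+\delta}\le p\le n^{1+\delta_0},\qquad 0\le\mu\le1 .$$
Then \eqref{system} has a weak solution $u\in HW^{1,\infty}_{\mathrm{loc}}(\Hn;\R^n)$ such that
\begin{enumerate}[(i)]
\item $u$ is homogeneous of degree one with respect to the group dilations,
\item $n\le|\X u|^2\le n+1$ almost everywhere,
\item $\X u$ is essentially discontinuous at every point of an $n$-dimensional horizontal subgroup.
\end{enumerate}
\end{theorem}

By (ii), the system is uniformly elliptic along $u$. The singularity therefore has nothing to do with the degeneracy of the $p$-Laplacian.

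\textbf{Consequences :} Theorem \ref{main} disproves every part of the conjecture in \cite{MallickSil}.

\begin{corollary}\label{cor}
For every sufficiently large $p$ there are $n<p$ and a Lipschitz solution $u:\Hn\to\R^n$ of the $p$-Laplace system for which the excess of $\X u$, and that of $|\X u|^{\frac{p-2}2}\X u$, on $B_\rho(0)$ are positive and independent of $\rho$. In particular \eqref{excess} fails. So do the H\"older estimates and the nonlinear Stein theorem of \cite{MallickSil}, even with constant coefficients and zero right hand side.
\end{corollary}

\textbf{The construction :} In coordinates $(x,y,t)$, the solution is close to two different linear maps in the half-spaces $\{\pm t>0\}$. They are joined across a layer around $\{t=0\}$. In high dimension $|y|^2$ acts as a time variable, and the layer is the classical viscous shock of Burgers' equation. Far outside the layer, the equation for $\log|\X u|$ has a drift which vanishes at a \emph{sonic point}. This produces one solvability condition $\kappa=0$.

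If all components of $u$ have the same weight, the problem is essentially scalar, and the maximum principle gives $\kappa<0$. If half of the components are given a slightly larger weight, the layer emits a slowly decaying tail. The tail enters the commutator term of Bochner's formula and makes $\kappa>0$. An intermediate weight gives the solution.

Two of these ideas have antecedents in other problems. The passage from high-dimensional elliptic equations to parabolic ones appears in Perelman \cite{Perelman} and Davey \cite{Davey}. Conditions at a sonic point are familiar from self-similar compressible flows, see \cite{MRRS}. The proof below uses no result from these papers.

\textbf{Future directions :} The construction needs $n$ large and $p>n$. It does not determine the least $n$ or $p$ for which singularities occur, and it does not produce unbounded horizontal gradients.

\textbf{Organization :} Section \ref{sec:prelim} reduces \eqref{system} to two equations in two variables. Section \ref{sec:approx} constructs an approximate solution and computes its tail. Section \ref{sec:exist} corrects it to a solution up to the obstruction $\kappa$. Section \ref{sec:sign} finds the sign of $\kappa$, and Section \ref{sec:proofs} concludes.

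\section{Preliminaries}\label{sec:prelim}
\subsection{Heisenberg groups}
We use coordinates $(x,y,t)\in\R^n\times\R^n\times\R$ in which
$$X_i=\partial_{x_i}+y_i\partial_t,\qquad X_{n+i}=\partial_{y_i},\qquad 1\le i\le n .$$
They come from exponential coordinates $(x,y,t')$ by the measure preserving substitution $t=\frac12x\cdot y-t'$. The dilations are $(\lambda x,\lambda y,\lambda^2t)$. We write $\X u=(X_1u,\dots,X_{2n}u)$ and $\operatorname{div}_{\mathbb H}F=\sum X_iF_i$, and $|\X u|$ is the Euclidean norm of the matrix $\X u$. Weak solutions are solutions in the sense of distributions.

\subsection{Parameters}
Write $n=2k$ and define $M,\gamma,\beta>0$ by
$$p-2=M^2(n+\mu^2)+M,\qquad\gamma=M^{-1},\qquad n\beta^2=\gamma .$$
Then $k^{\delta/3}\le M\le k^{\delta_0}$ for large $k$. A small absolute constant $R\in(0,1/8)$ will be fixed in Section \ref{sec:exist}. The anisotropy parameter $\e$ ranges over $[0,R^2]$.

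\begin{notation}
We always take $k$ sufficiently large. Constants may depend on $\delta$ and $R$ unless they are called absolute, but never on $k,M,\mu$. We write $F=\tO(a)$ if $|F|\le CM^{C_0}a$ with an \emph{absolute} exponent $C_0$. Only finitely many such exponents occur, and we choose $\delta_0$ so that $M^{C_0+10}\le k^{1/10}$ for all of them.
\end{notation}

\subsection{Reduction to two variables}
Split $y=(y^+,y^-)\in\R^k\times\R^k$ and put $G_\pm=1\pm\e$. For $1\le i\le n$, let $G_i$ be the value $G_\pm$ of the block containing $i$, and let $G=\operatorname{diag}(G_i)$. We look for
\begin{equation}\label{ansatz}
u_i=\sqrt{G_i}\,\big(x_i+\beta V_i(y,s)\big),\qquad s=\beta t .
\end{equation}
Set $r=|y|^2/n$ and
$$L=\Delta_y+\gamma r\partial_s^2,\qquad\Gamma(f,g)=\nabla_yf\cdot\nabla_yg+\gamma rf_sg_s,\qquad\Gamma(f)=\Gamma(f,f).$$
Then $|\X u|^2=n+\gamma E$, and $(\mu^2+|\X u|^2)^{(p-2)/2}$ is a constant multiple of $e^\phi$, where
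\begin{equation}\label{Ephi}
E=\frac1n\sum_iG_i\big(2y_i\partial_sV_i+\Gamma(V_i)\big),\qquad\phi=\frac{p-2}2\log\Big(1+\frac{M(E-1)}{p-2}\Big).
\end{equation}
System \eqref{system} becomes
\begin{equation}\label{Veq}
LV_i+\Gamma(\phi,V_i)+y_i\phi_s=0,\qquad1\le i\le n .
\end{equation}

Let $r_\pm=|y^\pm|^2/k$, so that $r=(r_++r_-)/2$. Define
$$\xi=\tfrac\e2(r_+-r_-),\qquad\nu=r+\xi,\qquad\theta=s/r,\qquad\sigma=\xi/r\in[-\e,\e].$$
We take $V_i=\Psi_\pm y_i$ in the two blocks, where
$$\Psi_\pm=\Psi(\theta,\sigma)\pm\frac\e k\chi(\theta,\sigma)$$
and $\Psi,\chi$ are odd in $\theta$. On functions of $(r,\xi,s)$ we have $2\partial_{r_\pm}=\partial_\pm:=\partial_r\pm\e\partial_\xi$, and
\begin{align*}
L&=2\partial_r+\gamma r\partial_s^2+\tfrac2k\big(r\partial_r^2+2\xi\partial_r\partial_\xi+\e^2r\partial_\xi^2\big),\\
\Gamma(f)&=\gamma rf_s^2+\tfrac2k\big(rf_r^2+2\xi f_rf_\xi+\e^2rf_\xi^2\big),\\
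E&=\tfrac12\sum_\pm G_\pm\Big(\Psi_\pm^2+2r_\pm\partial_s\Psi_\pm+\tfrac2kr_\pm\Psi_\pm\partial_\pm\Psi_\pm+r_\pm\Gamma(\Psi_\pm)\Big).
\end{align*}
The left side of \eqref{Veq} equals $r^{-1}y_i(\F_1\pm\frac\e k\F_2)$, where
\begin{align}
\F_1&=r\Big[L\Psi+\Gamma(\phi,\Psi)+\phi_s+\tfrac1k(2\Psi_r+\Psi\phi_r)+\tfrac{\e^2}{k^2}(2\chi_\xi+\chi\phi_\xi)\Big],\label{F1}\\
\F_2&=r\Big[L\chi+\Gamma(\phi,\chi)+2\Psi_\xi+\Psi\phi_\xi+\tfrac1k(2\chi_r+\chi\phi_r)\Big].\label{F2}
\end{align}
These are functions of $(\theta,\sigma)$, since on such functions
$$r\partial_s=\partial_\theta,\qquad r\partial_\xi=\partial_\sigma,\qquad r\partial_r=-\theta\partial_\theta-\sigma\partial_\sigma .$$
After the substitution $r_\pm=r\pm\xi/\e$, the expression for $E$ is even in $\e$ with at most a simple pole. Hence it is a polynomial in $\e^2$. So \eqref{F1} and \eqref{F2} make sense for all $\e\in[0,R^2]$, and for functions holomorphic in $|\sigma|<R$.

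We work on $\theta\ge0$. Except in Section \ref{sec:approx}, a prime denotes $\partial_\theta$. For a function $F(\theta,\sigma)$ we call the coefficient $F_m(\theta)$ of $\sigma^m$ its \emph{mode} $m$. A computation gives
\begin{gather}
rL(f\sigma^m)=(L_mf)\sigma^m+\tfrac{2\e^2}km(m-1)f\sigma^{m-2},\label{Lmodes}\\
L_m=\Big(\gamma+\frac{2\theta^2}k\Big)\partial_\theta^2-2\Big(1-\frac2k\Big)\theta\partial_\theta-\lambda_m,\qquad\lambda_m=2m+\frac{2m(m-1)}k .\notag
\end{gather}

\subsection{Function spaces}\label{sec:spaces}
Put $\varpi=(1+\theta)^{-1/2}$ and $\varpi_1=\varpi+M\varpi^3$. For series with real continuous modes, let $\mathcal A$, $\mathcal Y$, $\mathcal Y_1$ be the spaces with norm $\sum_mR^m\sup_\theta|F_m|/w$, where $w=1,\varpi,\varpi_1$ respectively. Then $\mathcal A$ is a Banach algebra and $\mathcal Y$ is an ideal in it. Let $\mathcal X$ consist of series with $F_m\in C^2[0,\infty)$, $F_m(0)=0$ and finite norm
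$$\|F\|_{\mathcal X}=\|F\|_{\mathcal A}+\sum_mR^m\sup_\theta\varpi^{-1}\Big(\lambda_m|F_m|+(1+\theta)|F_m'|+\big(1+\tfrac{\theta^2}k\big)|F_m''|\Big).$$

Let $\mathfrak D$ denote any of $\partial_\theta$, $k^{-1/2}\theta\partial_\theta$, $k^{-1/2}\partial_\sigma$. Interpolation between $F_m$ and $F_m''$, on intervals of length $((1+\theta^2/k)/\lambda_m)^{1/2}$, controls $\lambda_m^{1/2}(1+k^{-1/2}\theta)|F_m'|$. Therefore
\begin{equation}\label{Dbounds}
\|\theta F'\|_{\mathcal Y}+\|F_\sigma\|_{\mathcal Y}+\|\mathfrak DF\|_{\mathcal Y}+\|\mathfrak D\mathfrak DF\|_{\mathcal Y}\le C\|F\|_{\mathcal X}.
\end{equation}

Now $E$ is a polynomial with bounded coefficients in $\sigma$, $\Psi$, $\chi/k$, $\mathfrak D\Psi$, $\mathfrak D\chi/k$, and $\sigma$ occurs only in terms containing a derivative. So on bounded subsets of $\mathcal X^2$, the maps $\mathfrak D\phi$, $\F_1$, $\F_2$ are smooth with values in $\mathcal Y$. We record two structural facts.
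\begin{enumerate}[(a)]
\item Both $\phi$ and $\F_1$ depend on $\chi$ only through $\chi/k$.
\item Every derivative of $\phi$ in \eqref{F1} and \eqref{F2} has the form $\mathfrak D\phi$ with a bounded coefficient, except for $\Psi\phi_\sigma=k^{1/2}\Psi\,\mathfrak D\phi$ in $\F_2$.
\end{enumerate}

\section{An approximate solution and its tail}\label{sec:approx}
Dropping all terms with a factor $1/k$ leads to the system
\begin{align}
\Psi^2+2\nu\Psi_s+\gamma r\nu\Psi_s^2&=1+2\gamma\phi,\label{lim1}\\
2\Psi_r+\gamma r\Psi_{ss}+(1+\gamma r\Psi_s)\phi_s&=0,\label{lim2}\\
2\chi_r+\gamma r(\chi_{ss}+\phi_s\chi_s)+2\Psi_\xi+\Psi\phi_\xi&=0,\label{lim3}
\end{align}
which does not involve $\e$. Put
$$c_*=\int_0^\infty\frac{\zeta}{\cosh^4\zeta}\Big(\frac32+2\log\cosh\zeta\Big)d\zeta-\frac14 .$$
Since $\int_0^\infty\zeta\cosh^{-4}\zeta\,d\zeta=\frac23\log2-\frac16$, we have $c_*\ge\log2-\frac12>0$.

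\begin{proposition}\label{approx}
There are $\Psi^a,\chi^a$, bounded in $\mathcal X$, and $\phi^a$, with the following properties. The expansions hold for complex $|\sigma|\le1/4$ and may be differentiated.
\begin{enumerate}[(i)]
\item $\Psi^a=\tanh\frac\theta{2(1+\sigma)}+O(\gamma e^{-\theta/2})$ and $\phi^a=O(e^{-\theta/2})$.
\item For $\theta\ge1$,
$$\chi^a=c_0+c_1\frac\sigma\theta+O(\gamma\theta^{-2})+O(e^{-\theta/2}),$$
with constants $c_0=-2+O(\gamma)$ and $c_1=\gamma\,(c_*+O(\gamma))$.
\item At $(\Psi^a,\chi^a)$ we have $\phi=\phi^a+\tO(k^{-1})$ and $\|\F_1\|_{\mathcal Y}+\|\F_2\|_{\mathcal Y}=\tO(k^{-1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{\textbf{Step 1: Formal series.}} Let $\zeta=s/2\nu$, $H=\tanh\zeta$ and $S=1-H^2$. In this proof a prime denotes $\partial_\zeta$. We solve \eqref{lim1}--\eqref{lim3} by series $\sum\gamma^j\Psi^j$, $\sum\gamma^j\phi^j$, $\sum\gamma^j\chi^j$. Each term is a polynomial in $\xi/\nu=1-r/\nu$. Its coefficients are functions of $\zeta$, holomorphic in $\{|\zeta|<1\}\cup\{|\arg\zeta|<\pi/4\}$. Call such a function \emph{small} if each of its derivatives is bounded by a polynomial times $e^{-2\operatorname{Re}\zeta}$.

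At order zero we take
$$\Psi^0=H,\qquad\phi^0=-\int_\zeta^\infty4zS\,dz,\qquad\chi^0=-2H+\zeta S .$$
Indeed \eqref{lim2} and \eqref{lim3} then read $(\phi^0)'=4\zeta S$ and $(\chi^0)'=-S-2\zeta HS$.

At order $j\ge1$, the coefficients of $(\xi/\nu)^m$ in $\Psi^j,\phi^j,\chi^j$ are found in this order from equations
$$f'+2Hf=g,\qquad f'=g,\qquad\zeta f'+mf=g .$$
The right sides are already known, and are even, odd and odd respectively. We use the solutions
$$S\int_0^\zeta\frac gS\,dz,\qquad-\int_\zeta^\infty g\,dz,\qquad\zeta^{-m}\int_0^\zeta z^{m-1}g\,dz .$$
By induction, $\Psi^j$ and $\chi^j$ are odd and $\phi^j$ is even. The coefficients of $\Psi^j$ and $\phi^j$ are small for $j\ge1$.

For $|\zeta|\ge1$, the coefficient of $(\xi/\nu)^m$ in $\chi^j$ is, up to a small function, a finite combination of powers $\zeta^{-l}$ with $l\ge m$. To see this by induction, note that the only source which is not small is $r\chi^{j-1}_{ss}$. It contributes powers with $l\ge\max(m+1,3)$, so no logarithm arises. It also follows that $\zeta^{-1}$ occurs only for $m=1$, where it gives a multiple of $\xi/s=\sigma/\theta$.

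Define $\Psi^a,\phi^a,\chi^a$ by truncating at order $J=\lceil3/\delta\rceil$, so that $\gamma^J\le k^{-1}$. Since $2\zeta=\theta/(1+\sigma)$, we obtain (i), and also (ii) apart from the value of $c_1$. All derivatives of positive order of these functions, with respect to $\partial_\theta$, $\theta\partial_\theta$ and $\partial_\sigma$, are bounded in $\mathcal Y$. Hence the truncation errors and the terms dropped in \eqref{lim1}--\eqref{lim3} are $\tO(k^{-1})$. This proves (iii).\smallskip

\emph{\textbf{Step 2: The tail.}} The terms of order one are affine in $r/\nu$. Let $U,\Phi,K$ be the coefficients of $r/\nu$ in $\Psi^1,\phi^1,\chi^1$. Regard $(r,\nu)$ as independent, so that $\partial_\xi$ becomes $\partial_\nu$ and $\partial_r$ becomes $\partial_r+\partial_\nu$. The coefficient of $\gamma r/\nu^2$ in \eqref{lim2} gives $\frac12\Phi'=2(\zeta U)'-\frac14(S'+4\zeta S^2)$. Thus
\begin{equation}\label{Phi}
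\Phi=4\zeta U-\tfrac12S+2\int_\zeta^\infty zS^2\,dz .
\end{equation}
The same coefficient in \eqref{lim3} gives
$$2(\zeta K)'=\tfrac14\big((\chi^0)''+4\zeta S(\chi^0)'\big)-2(\zeta U)'-4\zeta^2SU-H(\zeta\Phi)'.$$
Integrate over $(0,\infty)$, integrate the last term by parts, and insert \eqref{Phi}. The terms containing $U$ cancel. Using $(\chi^0)'(0)=-1$ and $\int_0^\zeta zS\,dz=\zeta H-\log\cosh\zeta$, we find
\begin{align*}
2\lim_{\zeta\to\infty}\zeta K&=\frac14-\int_0^\infty\zeta S^2(1+2\zeta H)\,d\zeta+\int_0^\infty\zeta S^2\Big(-\frac12+2\zeta H-2\log\cosh\zeta\Big)d\zeta\\
&=-c_* .
\end{align*}
The coefficient of $\xi/\nu$ in $\chi^1$ is $-K$. So $\chi^1$ has the tail $c_*\xi/s$, and (ii) follows.
\end{proof}

\section{Solvability up to one obstruction}\label{sec:exist}
\subsection{Linear estimates}
From now on $H=\tanh(\theta/2)$, and
$$P_mf=L_mf+M(f'+Hf)' .$$
Fix a continuous cutoff $0\le b(\theta)\le1$, equal to $1$ on $[M/4,M]$ and supported in $[M/8,2M]$. All constants in this subsection are absolute.

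\begin{lemma}\label{linP}
There is a linear map $g\mapsto(f,\kappa)$ from $\mathcal Y_1$ to $\mathcal X\times\R$, of norm at most $CM$, such that $P_mf_m=g_m$ for $m\ge1$ and $P_0f_0=g_0+\kappa b$. It acts on each mode separately. If $|g_m|\le\varpi_1$, then
\begin{equation}\label{sharpP}
|f_m|+|f_m'|\le C,\qquad\lambda_m|f_m|+\big(M+\theta^2/k\big)|f_m''|\le C\varpi_1 .
\end{equation}
\end{lemma}

\begin{proof}
We fix $m$, omit it from $f$ and $g$, and assume $|g|\le\varpi_1$.\smallskip

\emph{\textbf{Step 1: Barriers for $m\ge1$.}} Let $h'+Hh=\varpi$ with $h(0)=1$. Then $h$ is comparable to $\varpi$, and $h=\varpi+O(\varpi^3)$, $h'=-\frac12\varpi^3+O(\varpi^5)$, $h''=O(\varpi^5)$. Hence
\begin{equation}\label{barrier}
P_mh\le-\big(\tfrac M2-C\big)\varpi^3+\big(1+\tfrac Ck\big)\varpi-\lambda_mh .
\end{equation}
For $m\ge1$ this is at most $-c\varpi_1$. So $P_m$ obeys the maximum principle on each interval $[0,N]$. Its Dirichlet Green operators converge monotonically as $N\to\infty$. The limit gives a solution with $f(0)=0$ and $|f|\le C\varpi$.

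Similarly, the solution of $h_1'+Hh_1=\varpi_1$, $h_1(0)=M$, is comparable to $\varpi_1$ and satisfies $P_mh_1\le C\varpi_1-\lambda_mh_1$. It is a barrier when $\lambda_m$ is large. Thus $\lambda_m|f|\le C\varpi_1$ for all $m\geq 1$.\smallskip

\emph{\textbf{Step 2: Derivatives.}} The function $v=f'$ solves
$$Av'+Bv=O(\varpi_1),\qquad A=M+\gamma+\frac{2\theta^2}k,\qquad B=MH-2\Big(1-\frac2k\Big)\theta .$$
The positive zero of $B$ is $M/2+O(1)$. Let $K$ be a large absolute constant. Interpolating between $f$ and $f''$ gives $|v|\le C$ on $[0,K]$. It also gives $|v|\le C\varpi/\sqrt M$ where $|\theta-M/2|\le K\sqrt M$.

On the two remaining intervals, $v_0=\varpi_1/|B|$ satisfies
$$\operatorname{sign}(B)\,(Av_0'+Bv_0)\ge\varpi_1/2 .$$
On the left interval we compare $v$ with $Cv_0$, integrating forward from $K$. On the right interval we integrate from infinity, with the integrating factor $\rho=\exp\int B/A$. Here $\rho$ is comparable to $\theta^{2-k}$ at infinity, so $\rho v\to0$ because $f$ is bounded. Altogether
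\begin{equation}\label{vbound}
|v|\le\frac{C\varpi_1}{|B|+\sqrt M}\qquad\text{for }\theta\ge K .
\end{equation}
This gives \eqref{sharpP} and the bound in $\mathcal X$.\smallskip

\emph{\textbf{Step 3: The mode $m=0$.}} Let $\eta$ increase continuously from $0$ to $1$ on $[M/20,M/10]$, and be constant elsewhere. By \eqref{barrier}, $(P_0-2\eta)h\le-c\varpi_1$. So Steps 1 and 2 solve $(P_0-2\eta)f^\flat=g$ with the same bounds. Next solve
$$Av'+Bv=-2\eta f^\flat+\kappa b,\qquad v=0\ \text{ on }[0,M/20],$$
choosing $\kappa$ so that $\rho v\to0$ at infinity. The measure $\rho\,d\theta/A$ concentrates near $M/2$, where $b=1$. Hence $|\kappa|\le CM^{-1/2}$.

The comparison of Step 2, with Gronwall's inequality on the middle interval, gives \eqref{vbound} again. Thus $f^\sharp=\int_0^\theta v$ is bounded by $CM^{-1/2}\log M$, and
$$P_0(f^\flat+f^\sharp)=g+\kappa b+MH'f^\sharp .$$
The last term is $O(e^{-M/40}\varpi_1)$, and a Neumann series removes it.
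\end{proof}

\begin{lemma}\label{linL}
There is a linear map $g\mapsto f$ from $\mathcal Y$ to $\mathcal X$, of norm at most $CM$, such that $L_mf_m=g_m$ for all $m$. It acts on each mode separately. If $|g_m|\le\varpi$, then
\begin{equation}\label{sharpL}
\lambda_m|f_m|+(\sqrt\gamma+\theta)|f_m'|\le C\varpi .
\end{equation}
\end{lemma}

\begin{proof}
For $m\ge1$ we have $L_m\varpi\le-\lambda_m\varpi/3$. As before, this gives a solution with $f(0)=0$ and $\lambda_m|f|\le3\varpi$. Write the equation as $Af''+Bf'=\tilde g$, where now $A=\gamma+2\theta^2/k$, $B=-2(1-2/k)\theta$ and $|\tilde g|\le4\varpi$. With $\rho=\exp\int B/A$,
$$f'=-\rho^{-1}\int_\theta^\infty\rho\tilde g/A .$$
For $m=0$ we use this formula and $f(0)=0$ as the definition of $f$. The function $v_0=\varpi/(\sqrt\gamma+\theta)$ satisfies $Av_0'+Bv_0\le-c\varpi$. Hence $|f'|\le Cv_0$. It follows that $A|f''|\le C\varpi$ and $|f|\le C\log M$.
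\end{proof}

\subsection{The nonlinear problem}
\begin{proposition}\label{exist}
Let $R$ be a sufficiently small absolute constant. For each $\e\in[0,R^2]$ there is $(\Psi,\chi,\kappa)\in\mathcal X^2\times\R$, depending continuously on $\e$, such that
\begin{equation}\label{forced}
\F_1=\kappa b,\qquad\F_2=0,
\end{equation}
and
\begin{equation}\label{close}
\|\Psi-\Psi^a\|_{\mathcal X}+|\kappa|=\tO(k^{-1}),\qquad\|\chi-\chi^a\|_{\mathcal X}=\tO(k^{-1/4}).
\end{equation}
On $\{M/4\le\theta\le M,\ |\sigma|\le3R/4\}$, the same bounds hold pointwise for all derivatives of $\Psi-\Psi^a$ and $\chi-\chi^a$ of order at most $100$.
\end{proposition}

\begin{proof}
\emph{\textbf{Step 1: The fixed point map.}} Given $g=(g^1,g^2)\in\mathcal Y_1\times\mathcal Y$, let $(f^1,\kappa)$ and $f^2$ be given by Lemmas \ref{linP} and \ref{linL}. Put $\Psi=\Psi^a+f^1$, $\chi=\chi^a+f^2$ and
$$\mathcal T(g)=g-(\F_1-\kappa b,\F_2),\qquad\|g\|=\|g^1\|_{\mathcal Y_1}+k^{-3/4}\|g^2\|_{\mathcal Y}.$$
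By Proposition \ref{approx}, $\|\mathcal T(0)\|\le\varrho$ for some $\varrho=\tO(k^{-1})$. On the ball $\|g\|\le2\varrho$, the bounds \eqref{close} hold. We show that $\|D\mathcal T\|\le1/2$ there.\smallskip

\emph{\textbf{Step 2: Contraction.}} We use \eqref{Dbounds} and facts (a), (b) of Section \ref{sec:spaces}. As maps from $\mathcal X$ to $\mathcal Y$,
$$\partial_\chi\F_1=\tO(k^{-1}),\qquad\partial_\Psi\F_2=\tO(k^{1/2}).$$
In the norm $\|g\|$, both off-diagonal blocks of $D\mathcal T$ are therefore $\tO(k^{-1/4})$.

For the diagonal blocks, note that $k^{-1/2}\theta\partial_\theta$ and $k^{-1/2}\partial_\sigma$ produce a factor $k^{-1/2}$ when they fall on the approximate solution. Also $k^{-1}r\partial_r$ and $k^{-1}\partial_\sigma$ have the form $k^{-1/2}\mathfrak D$. Hence, up to operators of norm $\tO(k^{-1/2})$,
\begin{align*}
\partial_\chi\F_2\,f&=rLf+\gamma(\phi^a)'f',\\
\partial_\Psi\F_1\,f&=rLf+\gamma(\phi^a)'f'\\
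&\quad+M\big(1+\gamma(\Psi^a)'\big)\Big(\Psi^af+(1+\sigma)\big(1+\gamma(\Psi^a)'\big)f'\Big)'.
\end{align*}
We compare these with $L_m$ and $P_m$, using \eqref{sharpP} and \eqref{sharpL}.
\begin{itemize}
\item The last term of \eqref{Lmodes} contributes at most $C\e^2/R^2\le CR^2$ to either block.
\item The term $\gamma(\phi^a)'f'$ contributes $O(\sqrt\gamma)$.
\item The term $M\sigma f''$ contributes at most $CR$.
\item The other terms are $Mf$, $Mf'$ or $Mf''$ multiplied by a series $F$ with $\|e^{\theta/2}F\|_{\mathcal A}\le CR+O(\gamma)$. This follows from Proposition \ref{approx}(i) and Cauchy's estimate. Since $Me^{-\theta/2}\le C\varpi_1$, they contribute $CR+O(\gamma)$.
\end{itemize}
The constants multiplying $R$ are absolute. We fix $R$ small and then take $k$ large. Then $\mathcal T$ is a contraction of the ball, uniformly in $\e$. Its fixed point solves \eqref{forced} and is continuous in $\e$.\smallskip

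\emph{\textbf{Step 3: Higher derivatives.}} Let $M/4\le\theta\le M$. Here $b=1$, powers of $\theta$ are $\tO(1)$, and $\sigma$-derivatives are controlled by Cauchy's estimate on a smaller disc. Up to $\tO(k^{-1})$, the coefficient matrix of $(\Psi'',\chi'')$ in \eqref{forced} is lower triangular, with diagonal $(M(1+\sigma)+\gamma,\gamma)$. Its inverse is $\tO(1)$. So \eqref{forced} can be solved for $(f^1)''$ and $(f^2)''$ in terms of $f^1$, $f^2$, their first $\theta$-derivatives, and $\sigma$-derivatives of these. In the equation for $f^1$, the function $f^2$ occurs only with a factor $1/k$, and the inhomogeneous terms are $\tO(k^{-1})$. Differentiating repeatedly, on shrinking discs, gives the last assertion.
\end{proof}

\section{The sign of the obstruction}\label{sec:sign}
Let $\kappa(\e)$ be the number given by Proposition \ref{exist}.

\subsection{The isotropic case}
\begin{proposition}\label{iso}
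We have $\kappa(0)<0$.
\end{proposition}

\begin{proof}
For $\e=0$, the restriction of $\F_1=\kappa b$ to $\sigma=0$ is an equation for $f=\Psi(\cdot,0)$ alone. With $\ell=1-\theta f/k+(\gamma+2\theta^2/k)f'$, it reads
$$\Big(\gamma+\frac{2\theta^2}k\Big)f''-2\Big(1-\frac1k\Big)\theta f'+\ell\,\frac{d\phi}{dE}\,E'=\kappa b,$$
where $E=f^2+2f'-\frac2k\theta ff'+(\gamma+\frac{2\theta^2}k)(f')^2$. We have $E'=2\ell f''+\ell_1f'$ with $\ell_1$ bounded. Also $|\ell|\le C(1+\theta/k)$ and $0<d\phi/dE\le M$. So the equation has the form $Af''+Bf'=\kappa b$, with $A>0$ everywhere and $B<0$ for large $\theta$.

If $\kappa\ge0$, then $f'\exp\int B/A$ is nondecreasing. Since $f'(0)=\frac12+o(1)>0$, it follows that $f'$ has a positive lower bound for large $\theta$. This is impossible, because $f$ is bounded.
\end{proof}

\subsection{General setting in the sonic region}
In the rest of this section $\e=R^2$ and $q=1-\e^2$. Our goal is the following.

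\begin{proposition}\label{aniso}
As $k\to\infty$,
$$\kappa(R^2)=\frac{16\,\e^4q\,c_*}{k^3M^2}\,(1+o(1))>0 .$$
\end{proposition}

Let $\bar\psi$ and $\bar\chi$ be the values of $\Psi+\e^2\chi/k$ and $\chi$ at $(\theta,\sigma)=(M/2,0)$. Then $\bar\psi=1+\tO(k^{-1})$ and $\bar\chi=-2+o(1)$. Put
\begin{gather*}
\psi=\Psi+\frac{\e^2}k\chi-\bar\psi,\qquad\tchi=\chi-\bar\chi,\qquad z_\pm=\pm\e-\e^2,\\
a_\pm=\bar\psi+\frac{z_\pm}k\bar\chi,\qquad w_\pm=\psi+\frac{z_\pm}k\tchi .
\end{gather*}
Then $V_i=a_iy_i+W_i$ with $W_i=w_\pm y_i$. Note that $G_\pm z_\pm=\pm\e q$. The sonic point is $\theta_*=M\bar\psi/2$.

\begin{notation}
We work on an interval centered at $\theta_*$, of length comparable to $M$ and contained in $[M/4,M]$. For a function of $\theta$, we now write $F=O(a)$ if $|F^{(j)}|\le CaM^{-j}$ for $j\le j_0$. Bounds $\tO(a)$ also include $j_0$ derivatives, and hold uniformly on a disc $|\sigma|\le R'$ with $R'>R/2$. We start with $j_0=100$, and reduce $j_0$, the interval and the disc finitely many times.

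The symbol $\N$ denotes a linear differential operator in $M\partial_\theta$ and $\partial_\sigma$ of bounded order, with at most two $\sigma$-derivatives. Its coefficients are polynomials in $\sigma$ and $\theta/M$ with bounded coefficients. We write $\N_1$ if there is at most one $\sigma$-derivative.
\end{notation}

Let $\varphi$ be $\phi$ minus its value at the linear map $V_i=a_iy_i$, and let $\tau=M^{-2}$. By Propositions \ref{approx} and \ref{exist},
\begin{equation}\label{start}
\psi,\ w_\pm,\ \varphi=\tO(k^{-1}),\qquad\tchi=c_1\frac\sigma\theta+O(\tau/M),\qquad\frac{c_1}\theta=O(\tau).
\end{equation}
With $\D_i=y_i\partial_s+a_i\partial_{y_i}$, the equations \eqref{forced} and \eqref{Ephi} become
\begin{gather}
LW_i+\D_i\varphi=\frac\kappa ry_i-\Gamma(\varphi,W_i),\label{Weq}\\
\frac\varphi M=\frac1n\sum_iG_i\D_iW_i+Q+\tO(k^{-2})\,\varphi,\qquad Q=\frac1{2n}\sum_iG_i\Gamma(W_i).\label{constraint}
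\end{gather}
We split $\frac1n\sum G_i\D_iW_i=\bar\psi d+\mathfrak n+\mathfrak e$, where
\begin{equation}\label{pieces}
\begin{aligned}
d&=\tfrac1n\operatorname{div}_y(GW)=\psi+k^{-1}\N_1\psi+k^{-2}\N_1\tchi,\\
\mathfrak n&=\tfrac1nGy\cdot W_s=(1+\sigma)\psi'+\tfrac qk\sigma\tchi',\\
\mathfrak e&=\tfrac1n\sum_iG_i(a_i-\bar\psi)\partial_{y_i}W_i=\tfrac{\e^2q\bar\chi}{k^2}\tchi+k^{-2}\N_1\psi+k^{-3}\N_1\tchi .
\end{aligned}
\end{equation}
Finally, let
$$P^\circ=(M+\gamma)\partial_\theta^2+2(\theta_*-\theta)\partial_\theta-2\sigma\partial_\sigma,$$
and let $P^\circ_m$ be its action on mode $m$.

\begin{lemma}\label{local}
Suppose $F=\tO(1)$ and $g=O(a)$, where $a\ge k^{-10}$. Then, on a smaller interval:
\begin{enumerate}[(i)]
\item if $P_m^\circ F=g$ with $m\ge1$, then $F=O(a)$;
\item if $P_0^\circ F=K+g$ with $K$ constant, then $F'=O(a/M)$ and $K=O(a)$;
\item if $\gamma F''-2\theta F'=g$, then $F'=O(a/M)$.
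\end{enumerate}
\end{lemma}

\begin{proof}
Differentiation gives $P^\circ_{m+j}F^{(j)}=g^{(j)}$. For $m+j\ge1$, the function $\exp((\theta-\theta_*)^2/4M)$ is a supersolution. On a smaller concentric interval, the maximum principle therefore yields
$$|F^{(j)}|\le\sup|g^{(j)}|+e^{-cM}\sup|F^{(j)}| .$$
This proves (i) and the first part of (ii). Evaluating the equation at $\theta_*$ bounds $K$. For (iii), integrate the first order equation for $F'$ from the right endpoint, whose influence decays exponentially. Then differentiate the equation and repeat.
\end{proof}

\subsection{Proof of Proposition \ref{aniso}}
\begin{proof}
\emph{\textbf{Step 1: Sizes of the first modes.}} Divide \eqref{Weq} by $y_i$, average over the two blocks with weights $G_\pm/2$, and insert \eqref{constraint} and \eqref{pieces}. This gives
\begin{equation}\label{psieq}
P^\circ\psi=\kappa-M\sigma\psi''-\frac{qM}k\sigma\tchi''+\frac Mk\N\psi+\frac1{k^2}\N\tchi+Z .
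\end{equation}
Here $Z$ consists of terms $\tO(k^{-3})$ and of terms quadratic in $(w_\pm,\varphi)$. So $Z=\tO(k^{-2})$. In a quadratic term, a $\sigma$-derivative always comes with an extra factor $1/k$. Hence $Z_0,Z_1=\tO(k^{-3})$ as soon as the modes $0$ of $w_\pm$ and $\varphi$ are $\tO(k^{-2})$. Also, $\F_2=0$ at $\sigma=0$ reads
\begin{equation}\label{chieq}
\gamma\tchi_0''-2\theta\tchi_0'=\frac1k(\N\tchi)_0-2\psi_1-\Psi_0\varphi_1-\gamma\varphi_0'\tchi_0'+\tO(k^{-2}).
\end{equation}

We apply Lemma \ref{local} repeatedly, using $\psi_0(M/2)=\tchi_0(M/2)=0$. By \eqref{start}, the last three terms of \eqref{psieq} are $\tO(k^{-2})$. Mode $0$ gives $\kappa,\psi_0=\tO(k^{-2})$, and \eqref{chieq} gives $\tchi_0=\tO(k^{-1})$. Mode $1$ then gives $\psi_1=\tO(k^{-2})$. So $\varphi_0,\varphi_1=\tO(k^{-2})$ by \eqref{constraint}. Returning to \eqref{chieq}, we get $\tchi_0=O(\tau/k)$. Modes $2$ and $3$ give $\psi_2,\psi_3=O(\tau/kM)$.

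With these bounds, the last three terms of \eqref{psieq} are $O(\tau/k^2)$ in modes $0$ and $1$. Using these two modes again, and then \eqref{pieces}, we arrive at
\begin{equation}\label{sizes}
\begin{gathered}
\kappa,\ \psi_0,\ \psi_1,\ d_0,\ d_1=O\Big(\frac\tau{k^2}\Big),\qquad\psi_2,\ \psi_3,\ d_2,\ d_3=O\Big(\frac\tau{kM}\Big),\\
\tchi_0=O\Big(\frac\tau k\Big),\qquad\varphi_0,\ \varphi_1=\tO(k^{-2}).
\end{gathered}
\end{equation}

\emph{\textbf{Step 2: Bochner's formula.}} Apply $L$ to \eqref{constraint}, and use \eqref{Weq} together with
$$[L,\D_i]=2\partial_{y_i}\partial_s-\frac{2\gamma}na_iy_i\partial_s^2 .$$
The first term of this commutator is the one that is absent in Euclidean space. We obtain
\begin{equation}\label{bochner0}
rL\varphi+\frac{Mr}n\sum_iG_i\D_i^2\varphi=M\kappa+2Md'+Y,
\end{equation}
where
\begin{align*}
Y&=MrLQ-\frac{2r}{n^2}\sum_iG_ia_iy_i\partial_s^2W_i-\frac{Mr}n\sum_iG_i\D_i\Gamma(\varphi,W_i)\\
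&\quad+\tO(k^{-1})\kappa+rL\big(\tO(k^{-2})\varphi\big).
\end{align*}
As in Step 1, $Y=\tO(k^{-2})$ and $Y_0,Y_1=\tO(k^{-3})$. Expanding $\D_i^2=y_i^2\partial_s^2+a_i(1+2y_i\partial_{y_i})\partial_s+a_i^2\partial_{y_i}^2$ turns \eqref{bochner0} into
\begin{multline}\label{bochner}
rL\varphi+M(1+\sigma)\varphi''+M\bar\psi\varphi'+\frac{M\e^2}k\varphi_\sigma\\
=M\kappa+2Md'+\frac Mk(\theta\varphi'+\sigma\varphi_\sigma)+\frac1k\N_1\varphi+\frac M{k^2}\N\varphi+Y .
\end{multline}
Only derivatives of $\varphi$ occur here. Note that $rL+M\partial_\theta^2+M\bar\psi\partial_\theta=P^\circ+k^{-1}\N$.\smallskip

\emph{\textbf{Step 3: The modes $2$ and $1$.}} Modes $2$ and $3$ of \eqref{bochner} read
$$P_2^\circ\varphi_2=2Md_2'+\tO(k^{-2}),\qquad P_3^\circ\varphi_3=2Md_3'-M\varphi_2''+\tO(k^{-2}).$$
Hence $\varphi_2,\varphi_3=O(\tau/kM)$. In mode $2$ of \eqref{constraint}, the leading terms are then $d_2$ and $q\tchi_1'/k$. We also have $P_m^\circ\theta^{-m}=M(\theta^{-m})'+O(M^{-m-1})$. Lemma \ref{local}(i) therefore gives
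\begin{equation}\label{mode2}
d_2=\frac{qc_1}{k\theta^2}+O\Big(\frac\tau{kM^2}\Big),\qquad\varphi_2=\frac{2qc_1}{k\theta^2}+O\Big(\frac\tau{kM^2}\Big).
\end{equation}

Mode $0$ of \eqref{bochner} is $P_0^\circ\varphi_0=M\kappa+O(\tau/k^2)$, so $\varphi_0'=O(\tau/k^2M)$. Mode $1$ is then
$$P_1^\circ\varphi_1=2Md_1'-\frac{2M\e^2}k\varphi_2+O\Big(\frac\tau{k^2M}\Big),$$
so $\varphi_1=O(\tau/k^2)$. By \eqref{sizes}, $\mathfrak n_1=O(\tau/k^2M)$. Thus the leading terms in mode $1$ of \eqref{constraint} are $d_1$ and $\mathfrak e_1$, and
$$d_1=-\frac{\e^2q\bar\chi c_1}{k^2\theta}+O\Big(\frac\tau{k^2M}\Big).$$
Insert this and \eqref{mode2} in the equation for $\varphi_1$. We conclude that
\begin{equation}\label{mode1}
\varphi_1=\frac{\e^2q\,c_1(4-2\bar\chi)}{k^2\theta}+O\Big(\frac\tau{k^2M}\Big).
\end{equation}

\emph{\textbf{Step 4: Spherical means.}} Let $\av{\cdot}$ be the mean over the sphere $|y|^2=nr$, at fixed $s$. It commutes with $L$. The odd moments of $\sigma$ vanish, $\av{\sigma^2}=\e^2/(k+1)$, and $\av{\sigma^{2l}}=O(k^{-l})$. So for $F=\tO(a)$,
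\begin{equation}\label{mean}
\av F=F_0+\frac{\e^2}{k+1}F_2+\tO(ak^{-2}).
\end{equation}
The modes $0$ and $1$ of $w_\pm$ are $O(\tau/k^2)$ and $O(\tau/k)$. With \eqref{mean} and the previous steps, this gives
\begin{equation}\label{means}
\begin{gathered}
\av Q=O\Big(\frac{\tau^2}{k^3}\Big),\qquad\av{\mathfrak e}=O\Big(\frac\tau{k^3}\Big),\qquad\av{\sigma\varphi'}=O\Big(\frac\tau{k^3M}\Big),\\
\av{\N_1\varphi}=O\Big(\frac\tau{k^2}\Big),\qquad\av{\N\varphi}=O\Big(\frac\tau{kM}\Big),\qquad\av{\sigma\varphi_\sigma}=O\Big(\frac\tau{k^2M}\Big),
\end{gathered}
\end{equation}
where $\N_1$ and $\N$ have no term of order zero. The quadratic terms that contain a factor $\varphi$ have mode $0$ of size $\tO(k^{-4})$ and modes $1,2$ of size $\tO(k^{-3})$. Their means are therefore $\tO(k^{-4})$. The same holds for the error $\tO(k^{-2})\varphi$.

Averaging the vector field $GW$ over the orthogonal group gives the radial field $\mathfrak m(\theta)y$, where
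$$\mathfrak m=\frac{\av{Gy\cdot W}}{nr}=\Big\langle(1+\sigma)\psi+\frac qk\sigma\tchi\Big\rangle=O\Big(\frac\tau{k^2}\Big).$$
This averaging commutes with $L$ and with the divergence. In particular
$$\av d=\mathfrak m-k^{-1}\theta\mathfrak m',\qquad\av{\mathfrak n}=\mathfrak m' .$$
Multiply \eqref{Weq} by $G_i$ and average in the same way. Also take the mean of \eqref{constraint}. By \eqref{means},
$$\gamma\mathfrak m''-2\theta\mathfrak m'+\av\varphi'=\kappa+O\Big(\frac\tau{k^3}\Big),\qquad\frac{\av\varphi}M=\bar\psi\mathfrak m+\mathfrak m'+O\Big(\frac\tau{k^3}\Big).$$
Thus $P_0^\circ\mathfrak m=\kappa+O(\tau/k^3)$. Lemma \ref{local}(ii) now improves \eqref{sizes} by a factor $k$:
\begin{equation}\label{improved}
\kappa=O\Big(\frac\tau{k^3}\Big),\qquad\mathfrak m',\ \av d'=O\Big(\frac\tau{k^3M}\Big),\qquad\av\varphi'=O\Big(\frac\tau{k^3}\Big).
\end{equation}

\emph{\textbf{Step 5: Evaluation at the sonic point.}} We take the mean of \eqref{bochner}. The first term of $Y$ has mean $O(M\tau^2/k^3)$. The second equals $-\bar\psi\mathfrak n'/k$ plus $\tO(k^{-2})$ times $\theta$-derivatives of $w_\pm$, so its mean is $\tO(k^{-4})$. The remaining terms of $Y$ also have mean $\tO(k^{-4})$. Moreover $\av{\varphi_\sigma}=\varphi_1+O(\tau/k^2M)$. Hence \eqref{means} and \eqref{improved} give
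$$P_0^\circ\av\varphi+\frac{M\e^2}k\varphi_1=M\kappa+O\Big(\frac\tau{k^3}\Big).$$
At $\theta_*$ the drift vanishes, so $P_0^\circ\av\varphi=(M+\gamma)\av\varphi''=O(\tau/k^3)$ there. By \eqref{mode1},
$$\kappa=\frac{\e^4q\,c_1(4-2\bar\chi)}{k^3\theta_*}+O\Big(\frac1{k^3M^3}\Big).$$
Finally $Mc_1\to c_*$, $\bar\chi\to-2$ and $\theta_*/M\to1/2$. The proposition follows.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}\label{sec:proofs}
\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{exist}, \ref{iso} and \ref{aniso}, there is $\e\in(0,R^2)$ with $\kappa(\e)=0$. Extend the corresponding $\Psi$ and $\chi$ oddly in $\theta$, and define $u$ by \eqref{ansatz}, with $V=0$ on $\{y=0\}$. This is possible because $|\sigma|\le\e<R$. The map $u$ is homogeneous of degree one.

Since $\Psi,\chi\in\mathcal X$, we have $|V|\le C|y|$. The map $u$ is $C^1$ on $\{y\ne0\}$, and $C^2$ there on each side of $\{t=0\}$. By \eqref{lim1} and \eqref{close}, $E=1+O(\gamma)$ uniformly. As $|\X u|^2=n+\gamma E$, this proves (ii).

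For $t>0$ and $y\neq0$, the system \eqref{Veq} holds classically. It is invariant under $(s,V)\mapsto(-s,-V)$, so it holds for $t<0$ as well. The flux in \eqref{system} is continuous across $\{t=0,\ y\ne0\}$. Hence $u$ is a weak solution on $\{y\ne0\}$.

Now cut off test functions in $\{|y|<\rho\}$. Since $u$ and $\X u$ are locally bounded, the resulting errors are $O(\rho^{n-1})$. Letting $\rho\to0$ shows that $u\in HW^{1,\infty}_{\mathrm{loc}}$ and that \eqref{system} holds in all of $\Hn$.

The function $X_{n+1}u_1$ is continuous on $\{y\ne0\}$, independent of $x$, homogeneous of degree zero and odd in $t$. On $\{y_1=0\}$ it equals $\beta\sqrt{G_+}\,\Psi_+$, which is nonzero at $\theta=M/2$. Therefore it has no essential limit at any point of the subgroup $\{y=0,\ t=0\}$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The intervals $[n^{1+\delta_0/2},n^{1+\delta_0}]$, with $n$ large and even, cover a half-line. Apply Theorem \ref{main} with $\mu=0$. Both $\X u$ and $|\X u|^{(p-2)/2}\X u$ are nonconstant and homogeneous of degree zero. So their excesses on $B_\rho(0)$ are positive and independent of $\rho$. The other statements would force $\X u$ to be continuous.
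\end{proof}

\end{document}
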